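\documentclass[a4paper,abstract=true]{scrartcl}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathsf i}
\newcommand{\dd}{\,\mathsf d}
\newcommand{\pp}{\mathsf p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\tJ}{\widetilde J}
\newcommand{\tP}{\widetilde\Pi}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nn}[1]{\lVert#1\rVert}
\newcommand{\cs}[1]{\langle#1\rangle}

\begin{document}

\title{On the divergence of the transport coefficients of interacting fermions in the one-dimensional continuum}
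\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equilibrium dynamics of non-relativistic fermions on the line with a smooth pair potential of finite range, of arbitrary sign and strength, and without ultraviolet cutoff. We prove that transport is anomalous at every positive temperature and every chemical potential: the Green--Kubo integrals of the heat current and of the stress, taken along the sound ray, cannot both stay below $t^{1/3-\epsilon}$ up to time $t$. The exponent $1/3$ is the one predicted by Kardar--Parisi--Zhang scaling. The bound is uniform in the volume, and shows that the current correlations are not integrable in any thermodynamic limit. No assumption on ergodicity, clustering or the speed of propagation is made.
\end{abstract}

\section{Introduction}

One of the main reasons for constructing the time evolution of an infinite many-body system is the theory of transport. The heat conductivity and the viscosity of a gas are given by the Green--Kubo formulas, as space-time integrals of equilibrium current correlations in the thermodynamic limit \cite{Spo91}. Fourier's law and the Navier--Stokes equations presuppose that these integrals converge. Deciding this for a Hamiltonian system is a long-standing problem \cite{BLR00}.

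For fermions in the continuum, the work on the thermodynamic limit has concentrated on the existence of the dynamics. Interactions with an ultraviolet cutoff lead to a $C^*$-dynamical system on the CAR algebra \cite{NT90,GNRS20,HLS25}. Without a cutoff, Siebert constructed an extension of the CAR algebra which is invariant under the dynamics \cite{Sie24}, and later showed that the CAR algebra itself is not invariant \cite{Sie26}. A Lieb--Robinson bound in one dimension was recently obtained in \cite{LLS26}. These results do not address the behavior at long times. In that regime the continuum differs from the lattice in an essential way, because momentum is conserved and the gas carries sound.

Since the discovery of long-time tails \cite{AW70}, it has been expected that momentum conservation makes the transport coefficients infinite in low dimensions \cite{FNS77}. In one dimension, the Green--Kubo integral of the heat current up to time $t$ is predicted to grow like $t^{1/3}$, and sound peaks are predicted to broaden like $t^{2/3}$, as in the Kardar--Parisi--Zhang (KPZ) equation \cite{NR02,vB12,Spo14}. The same is expected for quantum fluids at positive temperature \cite{And80,ABG14}.

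Proofs of such a divergence are available for stochastic dynamics, such as the asymmetric exclusion process \cite{LQSY04,BS10} and oscillator chains with conservative noise \cite{BBO09,BG14}. For Hamiltonian dynamics, additional conservation laws imply ballistic transport by Mazur's inequality \cite{Maz69}, but they are expected only in integrable models. The argument of \cite{PC00} concerns the energy current before its convective part is subtracted, and therefore does not decide the question, cf.\ \cite{NR02}. Prosen \cite{Pro14} obtained finite positive lower bounds on diffusion constants from almost conserved quantities which are quadratic in the densities. The work closest to ours is that of Doyon \cite{Doy22}, who developed this idea further and derived the predicted superdiffusive exponents as lower bounds, assuming space-time clustering properties taken from the phenomenology. We are not aware of an unconditional proof for a Hamiltonian gas with a general interaction, whether classical or quantum.

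In this paper we give such a proof for the one-dimensional case of the Hamiltonian of \cite{Sie24}, with an arbitrary smooth potential of finite range. We obtain the predicted exponent $1/3$ as a lower bound. The estimate is uniform in the volume. It therefore holds for every infinite-volume limit of the time correlation functions, regardless of the algebra on which one chooses to realize the dynamics.

The mechanism is that a sound wave carries energy. If the Green--Kubo integrals were small, a thermally excited sound wave would survive for a long time. It would carry a heat current during all this time, which makes the Green--Kubo integral large. As in \cite{Pro14,Doy22}, we thus test the heat current against a product of two densities. In place of a clustering assumption we use two facts. First, the overlap with this product is given by a sum rule which follows from Galilean invariance. Second, its decay in time can be bounded, one frequency scale after the other, by the Green--Kubo integrals themselves. This multiscale step is related to Young's theory of integration \cite{You36} and to the second-order Boltzmann--Gibbs principle for stochastic systems \cite{GJ14}. The static estimates come from the Pauli principle, from double commutators as in \cite{DLS78}, and from local boosts and dilations as in \cite{Mer68}.

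Section~\ref{sec:model} contains the model, the results and a comparison with the predictions. In Section~\ref{sec:local} we bound local observables in the Gibbs state, and in Section~\ref{sec:fluct} we show that the momentum density and the currents have normal static fluctuations. The main theorem is proved in Section~\ref{sec:sound}.

\section{Model and main results}\label{sec:model}

Let $\Lambda:=\R/L\Z$, and let $\mathcal F$ be the fermionic Fock space over $L^2(\Lambda)$, with number operator $N$ and creation and annihilation operators $a^*(f)$, $a(f)$. Recall that $\nn{a(f)}=\nn f$, see \cite{BR2}. The length $L$ is always large, and compactly supported functions on $\R$ are also regarded as functions on $\Lambda$.

Let $V\in C_c^\infty(\R)$ be real and even. We write $\pp_i:=-\ii\partial_{x_i}$, $V_{ij}:=V(x_i-x_j)$ and $V'_{ij}:=V'(x_i-x_j)$. On each particle sector the Hamiltonian is
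\[
H:=\frac12\sum_i\pp_i^2+\frac12\sum_{i\neq j}V_{ij},
\]
which is one half of the operator in \cite{Sie24}. Fix $\beta>0$ and $\mu\in\R$, and put $K:=H-\mu N$. The kinetic energy of $N$ fermions in $\Lambda$ grows like $N^3$ and the interaction at most like $N^2$. Hence $Z:=\tr e^{-\beta K}$ is finite, and we define
\[
\varrho:=Z^{-1}e^{-\beta K},\qquad \omega(A):=\tr(\varrho A),\qquad \alpha_s(A):=e^{\ii sK}Ae^{-\ii sK}.
\]

For $f\in C^\infty(\Lambda)$, the densities of particle number, momentum and energy are
\[
n(f):=\sum_if(x_i),\quad p(f):=\frac12\sum_i\{\pp_i,f(x_i)\},\quad
e(f):=\frac12\sum_i\pp_if(x_i)\pp_i+\frac12\sum_{i\neq j}f(x_i)V_{ij}.
\]
The stress and the energy current are
\begin{align*}
\Pi(f)&:=\sum_i\pp_if(x_i)\pp_i-\frac14n(f'')-\frac12\sum_{i\neq j}V_{ij}'\int_{x_j}^{x_i}f,\\
J(f)&:=\frac14\sum_i\pp_i\{\pp_i,f(x_i)\}\pp_i+\frac14\sum_{i\neq j}\Big\{\pp_i,\ f(x_i)V_{ij}-V'_{ij}\int_{x_j}^{x_i}f\Big\},
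\end{align*}
where the integrals run along the shorter arc. Computing the commutators gives the conservation laws
\begin{equation}\label{eq:conservation}
\ii[K,n(f)]=p(f'),\qquad \ii[K,p(f)]=\Pi(f'),\qquad \ii[K,e(f)]=J(f').
\end{equation}

In the Green--Kubo formulas, the parts of the currents which belong to the Euler equations have to be subtracted. We fix real numbers $b_n,b_e,h$ with $b_n+b_eh>0$ and set
\[
\sigma:=b_nn+b_ee,\qquad \tP:=\Pi-\sigma,\qquad \tJ:=J-hp,\qquad c:=\sqrt{b_n+b_eh}.
\]
In the physical choice, $b_n$ and $b_e$ are the derivatives of the pressure with respect to the particle and energy densities, and $h$ is the enthalpy per particle. Then $\tJ$ is the heat current and $c$ is the speed of sound. Our results hold for every choice. So they require no regularity of the pressure, and the divergence is not caused by an incorrect subtraction.

Fix an even function $0\le\varphi\in C_c^\infty((-1,1))$ with $\int\varphi=1$. The current correlation functions are
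\[
S_J(x,s):=\operatorname{Re}\omega\big(\alpha_s(\tJ(\varphi(\cdot-x)))\,\tJ(\varphi)\big)-\omega(\tJ(\varphi))^2,\qquad x,s\in\R,
\]
and $S_\Pi$, which is defined in the same way with $\tP$. By Lemma~\ref{lem:local} below, they are bounded together with their first derivatives, uniformly in $L$. Hence every sequence of volumes tending to infinity has a subsequence along which both converge locally uniformly. We use $L=\infty$ to refer to any such limit.

For $A\in\{J,\Pi\}$, the Green--Kubo integral up to time $s$, in a strip of width $\ell$ around the sound ray, is
\begin{equation}\label{eq:GK}
\Gamma_A(\ell,s):=\int_{-s}^s\Big(1-\frac{|u|}s\Big)\int_\R e^{-(x-cu)^2/(2\ell^2)}S_A(x,u)\dd x\dd u .
\end{equation}
It is a multiple of a variance, see \eqref{eq:variance}, and thus non-negative. We put
\[
\kappa(\ell,t):=1+\sup_{0<s\le t}\Gamma_J(\ell,s),\qquad \eta(\ell,t):=1+\sup_{0<s\le t}\Gamma_\Pi(\ell,s).
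\]
In a fluid with normal transport, $S_J$ and $S_\Pi$ are integrable over $\R^2$. Then $\kappa$ and $\eta$ are bounded, and as $\ell,s\to\infty$ the integrals \eqref{eq:GK} converge to $2\beta^{-2}$ times the heat conductivity and $2\beta^{-1}$ times the viscosity. Our main result is that this never happens.

\begin{thm}\label{thm:main}
Let $V$, $\beta$, $\mu$, $b_n$, $b_e$, $h$ and $\varphi$ be as above, and let $\epsilon>0$. There is an $\ell_0$ such that for all $\ell\ge\ell_0$, $\ell\le t\le\ell^2$ and $\ell^2\le L\le\infty$, the numbers $\kappa=\kappa(\ell,t)$ and $\eta=\eta(\ell,t)$ satisfy
\begin{equation}\label{eq:main}
\kappa\,(\kappa+\eta)\ge\ell^{1-\epsilon}\qquad\text{or}\qquad \kappa\ge t\,\ell^{-1-\epsilon}.
\end{equation}
In particular, for all large $t$ and all $t^{4/3}\le L\le\infty$,
\[
\kappa(t^{2/3},t)+\eta(t^{2/3},t)\ge t^{1/3-\epsilon}.
\]
\end{thm}

The proof is given in Section~\ref{sec:sound}. The following consequence does not refer to the strip.

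\begin{cor}\label{cor:main}
Let $L=\infty$ and $I_A(t):=1+\int_{-t}^t\int_\R|S_A(x,s)|\dd x\dd s\in[1,\infty]$. For every $\epsilon>0$ and all large $t$,
\[
I_J(t)^2\,\big(I_J(t)+I_\Pi(t)\big)\ge t^{1-\epsilon}.
\]
In particular, $I_J(t)+I_\Pi(t)\ge t^{1/3-\epsilon}$.
\end{cor}

\begin{rem}
Linear growth of $I_\Pi$ corresponds to ballistic transport of momentum. As soon as $I_\Pi(t)=O(t^{1-\delta})$ for some $\delta>0$, the corollary shows that $I_J(t)$ itself diverges like a power of $t$. So the Green--Kubo formula for the heat conductivity is not absolutely convergent, except possibly when the viscosity diverges at an essentially ballistic rate.
\end{rem}

\subsubsection*{Comparison with the predictions}

For a generic non-integrable gas, nonlinear fluctuating hydrodynamics \cite{vB12,Spo14} predicts that $S_J(\cdot,s)$ and $S_\Pi(\cdot,s)$ have a peak at $x=cs$ of width $s^{2/3}$ and height $s^{-4/3}$. For $t=\ell^{3/2}$ this gives $\kappa\approx\eta\approx\ell^{1/2}=t^{1/3}$, which saturates both inequalities in \eqref{eq:main}. The exponents in Theorem~\ref{thm:main} are therefore expected to be optimal.

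We do not prove an upper bound. A matching one would have to use non-integrability, since transport in the ideal gas is ballistic. We also point out that our results concern the signed integral over a strip and the absolute integral over the whole line. They do not exclude cancellations between different regions of space in the signed integral over the whole line.

\section{Local observables in the Gibbs state}\label{sec:local}

From now on $L$ is finite, unless stated otherwise. Constants $C$ may depend on the data in Theorem~\ref{thm:main}, on fixed test functions and on fixed exponents, but never on $L$, $\ell$ or $t$.

Let $H^0$ be the kinetic energy. Let $\cO$ be the $*$-algebra of operators $A$ on $\bigcap_m\mathcal D((H^0+1)^m)$ for which there is an $r$ such that $(H^0+1)^mA(H^0+1)^{-m-r}$ is bounded for all $m\in\Z$. Since $V$ is smooth and $N^3$ is bounded by an $L$-dependent multiple of $H^0+1$, the operator $K-H^0$ has this property with $r=2/3$. So $K$ and $H^0$ generate the same scale of spaces, $\cO$ is invariant under $\alpha_s$ and under translations, and $\varrho^uA$ is trace class for $u>0$ and $A\in\cO$. All observables below belong to $\cO$, which justifies our manipulations of traces.

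Choose a joint eigenbasis of $K$ and the total momentum $P:=p(1)$, with eigenvalues $K_i$, $P_i$, and let $\varrho_i$ be the eigenvalues of $\varrho$. The matrix element $A_{ij}$ has \emph{frequency} $\nu=K_i-K_j$ and \emph{wave number} $k=P_i-P_j$. Multiplication of the matrix elements by $\nu$ and by $k$ defines commuting self-adjoint operators with respect to the inner product
\[
(A,B)_\omega:=\tfrac12\omega(A^*B+BA^*)=\tfrac12\sum_{i,j}(\varrho_i+\varrho_j)\overline{A_{ij}}B_{ij},
\]
whose norm we denote by $\nn\cdot_\omega$. Thus $\nu A=[K,A]$, and functions of $\nu$ and $k$ act on observables. We will also use
\[
\cs{A,B}:=\tr(\varrho^{1/2}A^*\varrho^{1/2}B)=\big(A,\cosh(\beta\nu/2)^{-1}B\big)_\omega .
\]
This is real and symmetric for self-adjoint $A$ and $B$, and $|\cs{A,B}|\le\nn A_\omega\nn B_\omega$.

Let $\nn\cdot_{(q)}$ be the Schatten norms. For $2\le q<\infty$ we set
\[
\nn A_q:=\max\big\{\nn{A\varrho^{1/q}}_{(q)},\nn{A^*\varrho^{1/q}}_{(q)}\big\},
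\]
so that $\nn A_\omega\le\nn A_2\le\sqrt2\nn A_\omega$.

\begin{lem}\label{lem:norms}
For operators in $\cO$ the following holds.
\begin{enumerate}[label=(\alph*)]
\item The function $1/q\mapsto\log\nn{A\varrho^{1/q}}_{(q)}$ is convex on $[0,1/2]$.
\item If $F(x)=\int e^{\ii sx}\dd m(s)$ for a measure $m$ of total variation $|m|$, then $\nn{F(\nu-vk)A}_q\le|m|\,\nn A_q$ for all $v\in\R$.
\item If $u_i\in[0,1/2]$ and $q_i\ge2$ satisfy $\sum_{i=1}^3u_i=\sum_{i=1}^31/q_i=1$, then
\[
|\tr(\varrho^{u_1}A_1\varrho^{u_2}A_2\varrho^{u_3}A_3)|\le\nn{A_1}_{q_1}\nn{A_2}_{q_2}\nn{A_3}_{q_3}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is the three lines theorem for Schatten norms \cite{Sim05}, applied to $z\mapsto A\varrho^z$. Part (b) holds because $e^{\ii s(\nu-vk)}$ is conjugation by a unitary which commutes with $\varrho$.

For (c), the three lines theorem gives $\nn{\varrho^xA\varrho^y}_{(q)}\le\nn A_q$ whenever $x,y\ge0$ and $x+y=1/q$. With cyclic indices we have $u_i\le1/2\le1/q_{i-1}+1/q_i$. By Hall's supply and demand condition, there are therefore $x_i,y_i\ge0$ with $x_i+y_i=1/q_i$ and $u_i=y_{i-1}+x_i$. Now apply H\"older's inequality to the operators $\varrho^{x_i}A_i\varrho^{y_i}$.
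\end{proof}

Next we show that large momenta are rarely occupied. The reason is that in one dimension a bounded region holds only $O(|\xi|)$ fermions with momenta below $|\xi|$, whereas a particle with momentum $\xi$ has energy $\xi^2/2$. For $\psi\in C_c^\infty(\R)$ and $\xi\in\R$ we write $\psi^\xi(x):=e^{\ii\xi x}\psi(x)$ and $\cs\xi:=1+|\xi|$. We also put $\mathsf u(f):=\nn{a(f)\varrho^{1/2}}_{(2)}=\omega(a^*(f)a(f))^{1/2}$.

\begin{lem}\label{lem:momenta}
For $\psi\in C_c^\infty(\R)$ and $M\ge2$ we have $\mathsf u(\psi^\xi)\le C\cs\xi^{-M}$. Moreover, $\omega(N)\ge L/C$.
\end{lem}
\begin{proof}
Let $m:=\sup_\xi\cs\xi^M\mathsf u(\varphi^\xi)$. This is finite for fixed $L$, since $\sum_i(1+\pp_i^2)^M\in\cO$. Every $\psi$ is a finite sum of translates of $\varphi$ multiplied by test functions. Writing the latter as Fourier integrals and using the translation invariance of $\omega$, we get
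\begin{equation}\label{eq:psi}
\mathsf u(\psi^\xi)\le Cm\cs\xi^{-M}.
\end{equation}
It remains to bound $m$ uniformly in $L$.

Write $V(x)=\int\check V(\zeta)e^{\ii\zeta x}\dd\zeta$, and let $\chi\in C_c^\infty(\R)$ be real and equal to $1$ on $[-1,1]+\operatorname{supp}V$. With $E:=\xi^2/2$, the anticommutation relations give $(\nu+E)a(\varphi^\xi)=-R_\xi$, where
\begin{equation}\label{eq:R}
R_\xi:=a\big((-\ii\xi\varphi'-\tfrac12\varphi''-\mu\varphi)^\xi\big)+\int\check V(\zeta)\,n(\chi^2e^{\ii\zeta\cdot})\,a(\varphi^{\xi+\zeta})\dd\zeta .
\end{equation}
As multiplication operators, $|n(\chi^2e^{\ii\zeta\cdot})|\le n(\chi^2)$. Furthermore,
\begin{equation}\label{eq:frame}
\chi^2=\frac1{2\pi}\int|\chi^\zeta\rangle\langle\chi^\zeta|\dd\zeta,\qquad\text{so that}\qquad n(\chi^2)=\frac1{2\pi}\int a^*(\chi^\zeta)a(\chi^\zeta)\dd\zeta .
\end{equation}
The annihilation operators are bounded and anticommute. Hence \eqref{eq:psi} yields
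\[
\nn{n(\chi^2)a(\varphi^\xi)\varrho^{1/2}}_{(2)}\le C\int\min\{\mathsf u(\chi^\zeta),\mathsf u(\varphi^\xi)\}\dd\zeta\le Cm\cs\xi^{1-M}.
\]
Since $\check V$ decays rapidly, it follows that $\nn{R_\xi\varrho^{1/2}}_{(2)}\le Cm\cs\xi^{1-M}$.

Now split the sum $\mathsf u(\varphi^\xi)^2=\sum_{i,j}\varrho_j|a(\varphi^\xi)_{ij}|^2$. The terms with $\nu\le-E/2$ satisfy $\varrho_j\le e^{-\beta E/2}\varrho_i$, and the others satisfy $\nu+E\ge E/2$. Thus, for $|\xi|\ge1$,
\[
\mathsf u(\varphi^\xi)\le e^{-\beta\xi^2/8}\nn\varphi+4\xi^{-2}\nn{R_\xi\varrho^{1/2}}_{(2)}\le C\cs\xi^{-M}\big(1+m/|\xi|\big).
\]
We use this for $|\xi|\ge2C$, and $\mathsf u(\varphi^\xi)\le\nn\varphi$ for the remaining $\xi$. This gives $m\le C'+m/2$ with $C'$ independent of $L$, and the first claim follows.

By \eqref{eq:R} and \eqref{eq:frame} we now also have $\nn{[K,a^*(\varphi)]\varrho^{1/2}}_{(2)}=\nn{R_0^*\varrho^{1/2}}_{(2)}\le C$. For any $E>0$, splitting the sum at $\nu=E$ gives
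\[
\nn\varphi^2-\mathsf u(\varphi)^2=\sum_{i,j}\varrho_j|a^*(\varphi)_{ij}|^2\le e^{\beta E}\mathsf u(\varphi)^2+CE^{-2}.
\]
Choosing $E$ large, we obtain $\mathsf u(\varphi)^2\ge1/C$. Since $\mathsf u(\varphi)^2\le2\nn\varphi^2\omega(N)/L$, the second claim follows.
\end{proof}

By an \emph{$r$-body operator} we mean $\sum\mathsf D_{i_1\ldots i_r}$, summed over distinct indices, where $\mathsf D$ is a differential operator on $\Lambda^r$. Its coefficients are required to be smooth, and to vanish unless the $r$ points lie within a fixed distance of each other. The densities and currents, and their commutators with $K$, are finite sums of such operators. For $1\le\ell\le L$ we introduce the weight
\[
w(x):=\sum_{m\in\Z}\big(1+(x+mL)^2/\ell^2\big)^{-1},\qquad\int_\Lambda w=\pi\ell .
\]

\begin{lem}\label{lem:local}
Let $A$ be an $r$-body operator of fixed order, and let $2\le q<\infty$.
\begin{enumerate}[label=(\alph*)]
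\item If the coefficients are supported in $I^r$ for an interval $I$ of fixed length, and each of their derivatives is bounded uniformly in $L$, then $\nn A_q\le C$.
\item If each derivative of the coefficients, including the zeroth, is bounded by a constant times $w(x_1)$, then $\nn A_q\le C\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) By translation invariance we may fix $I$. Choose $\chi=1$ near $I$ and insert \eqref{eq:frame} on both sides of $\mathsf D$ in each variable. We obtain
\[
A=\iint d(\xi,\zeta)\,a^*(\chi^{\xi_1})\cdots a^*(\chi^{\xi_r})\,a(\chi^{\zeta_r})\cdots a(\chi^{\zeta_1})\dd\xi\dd\zeta ,
\]
where integration by parts gives $|d(\xi,\zeta)|\le C(1+|\xi-\zeta|)^{-r-1}(1+|\zeta|)^{o}$, with $o$ the order of $\mathsf D$. We multiply by $\varrho^{1/q}$ and move the annihilation operator with the largest $|\zeta_j|$ to the right. By Lemma~\ref{lem:norms}(a),
\[
\nn{a(\chi^{\zeta_j})\varrho^{1/q}}_{(q)}\le C\,\mathsf u(\chi^{\zeta_j})^{2/q}.
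\]
This decays faster than any power of $|\zeta|$ by Lemma~\ref{lem:momenta}, so the integral is bounded. The same argument applies to $A^*$.

(b) Insert $1=\int_\Lambda\varphi(x_1-y)\dd y$ into the coefficients. By (a), the integrand has norm at most $Cw(y)$.
\end{proof}

\section{Fluctuations of the momentum density and the currents}\label{sec:fluct}

Lemma~\ref{lem:local} bounds a density smeared over a length $\ell$ by $C\ell$. In this section we improve this to $C\ell^{1/2}$ for those fields which are time derivatives.

For a field $A$ and $k\in\frac{2\pi}L\Z$ we write $A_k:=A(e^{\ii k\cdot})$. This observable has wave number $k$. With $\widehat f(k):=\int_\Lambda e^{-\ii kx}f(x)\dd x$ we have $A(f)=L^{-1}\sum_k\widehat f(k)A_k$. The conservation laws \eqref{eq:conservation} become
\begin{equation}\label{eq:conservation2}
\nu\,n(f)=k\,p(f),\qquad\nu\,p(f)=k\,\Pi(f),\qquad\nu\,e(f)=k\,J(f).
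\end{equation}

\begin{lem}\label{lem:variances}
For $0<|k|\le1/C$ we have
\[
\nn{p_k}_\omega^2+\nn{\Pi_k}_\omega^2+\nn{J_k}_\omega^2\le CL,\qquad\cs{p_k,p_k}\ge L/C .
\]
\end{lem}
\begin{proof}
For every $B\in\cO$, evaluation in the eigenbasis gives
\begin{equation}\label{eq:double}
\omega([B^*,[K,B]])=2\big(B,\nu\tanh(\beta\nu/2)B\big)_\omega .
\end{equation}
Let $(B,A)$ be one of the pairs $(n,p)$, $(p,\Pi)$, $(e,J)$. Since $\nu B_k=kA_k$, we get
\begin{equation}\label{eq:fsum}
2\big(A_k,\nu^{-1}\tanh(\beta\nu/2)A_k\big)_\omega=k^{-1}\omega([B_k^*,A_k]).
\end{equation}
By translation invariance,
\[
|\widehat\varphi(k)|^2\,\omega([B_k^*,A_k])=L\int_\Lambda e^{\ii kx}\,\omega\big([B(\varphi),A(\varphi(\cdot-x))]\big)\dd x ,
\]
and $\widehat\varphi(k)\ge1/2$ for $|k|\le1$. The integrand is bounded by Lemma~\ref{lem:local}(a), and it vanishes outside a fixed interval. The integral is zero for $k=0$, because $B_0\in\{N,P,H\}$ commutes with $\varrho$. So it is $O(|k|)$, and \eqref{eq:fsum} is at most $CL$.

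The same formula, with $B$ and $A$ replaced by $A$ and $[K,A]$, gives $\omega([A_k^*,[K,A_k]])\le CL$. As $(\nu^{-1}+\nu)\tanh(\beta\nu/2)\ge1/C$, the upper bounds follow from \eqref{eq:double} and \eqref{eq:fsum}.

Finally, $[n_k^*,p_k]=kN$. Hence \eqref{eq:fsum} implies $\beta\nn{p_k}_\omega^2\ge\omega(N)$. Using $1/\cosh x\ge1-x^2/2$ and $\nu p_k=k\Pi_k$, we find $\cs{p_k,p_k}\ge\omega(N)/\beta-Ck^2L$. Lemma~\ref{lem:momenta} completes the proof.
\end{proof}

Fix an even function $F\in C_c^\infty((-1,1))$ with $0\le F\le1$ and $F=1$ on $[-1/2,1/2]$, and set
\[
F^v_\Delta:=F\big((\nu-vk)/\Delta\big),\qquad v\in\R,\ \Delta>0 .
\]
These filters preserve self-adjointness. By Lemma~\ref{lem:norms}(b) they are bounded in every norm $\nn\cdot_q$, uniformly in $v$ and $\Delta$.

\begin{lem}\label{lem:moments}
Let $g_0$ be a real Schwartz function with $\int g_0=0$, and let $g(x):=\sum_{m\in\Z}g_0((x+mL)/\ell)$. For $2\le q<\infty$, large $\ell\le L$ and all $\Delta>0$,
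\[
\nn{p(g)}_q\le C\ell^{1/2},\qquad\nn{(1-F^0_\Delta)p(g)}_q\le C\big(\ell^{-1/2}\Delta^{-1}+1\big).
\]
\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{eq:lowmoments}
\nn{F^0_1A}_q\le C\ell^{1/2}\qquad\text{for }A=p(g)\text{ and }A=\Pi(g).
\end{equation}
Let $G$ be a periodic primitive of $g$, and let $s=\pm\ell^{-1/2}$. We claim that in both cases there is a unitary $U$ such that, as quadratic forms,
\begin{equation}\label{eq:deform}
U^*KU\le K+sA+s^2Y,\qquad Y=Y^*,\qquad\nn Y_q\le C\ell .
\end{equation}
For $A=p(g)$ take the boost $U=e^{\ii sn(G)}$. It gives equality with $Y=\frac12n(g^2)$.

For $A=\Pi(g)$ consider the diffeomorphism $\Phi(x):=x-sG(x)$ of $\Lambda$. Let $U$ act on each particle by $(Uf)(\Phi(x))=\Phi'(x)^{-1/2}f(x)$. Then $V_{ij}$ is replaced by $V(x_i-x_j-s\int_{x_j}^{x_i}g)$, and
\[
\nn{(Uf)'}^2=\int\frac1{\Phi'^2}\Big|f'-\frac{\Phi''}{2\Phi'}f\Big|^2 .
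\]
The terms of first order in $s$ add up to $s\Pi(g)$. Since $g^2+g'^2\le Cw$, Taylor's formula bounds the remainder by $s^2Y$ with
\[
Y=C\sum_i\big(\pp_iw(x_i)\pp_i+w(x_i)\big)+C\sum_{i\ne j}w(x_i)\chi(x_i-x_j),
\]
for a suitable $0\le\chi\in C_c^\infty(\R)$. In both cases $\nn Y_q\le C\ell$ by Lemma~\ref{lem:local}(b).

For $j\in\Z$ let $E_j:=\one_{[j,j+1)}(K)$ and $Q_j:=E_{j-1}+E_j+E_{j+1}$. We define the seminorm
\[
\mathsf N(B):=\Big(Z^{-1}\sum_je^{-\beta j}\nn{Q_jBQ_j}_{(q)}^q\Big)^{1/q}.
\]
The projections $Q_j$ have finite rank, and they are mutually orthogonal when $j$ runs through a residue class modulo $3$. Passing to the block diagonal part does not increase a Schatten norm. Hence $\mathsf N(Y)\le C\nn Y_q\le C\ell$.

Let $M_j:=Q_j(sA+s^2Y)Q_j$. For $j$ in one residue class, choose orthonormal eigenbases of the $M_j$ in the ranges of the $Q_j$. Peierls' inequality states that $\sum_\psi e^{-\beta\cs{\psi,K\psi}}\le Z$ for every orthonormal family in the form domain of $K$. We apply it to the images of our eigenvectors under $U$. By \eqref{eq:deform}, and after adding the three classes,
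\[
Z^{-1}\sum_je^{-\beta j}\tr\big(Q_je^{-\beta M_j}\big)\le C .
\]
In particular, the negative parts satisfy $Z^{-1}\sum_je^{-\beta j}\nn{(M_j)_-}_{(q)}^q\le C$. The norm of the negative part of a self-adjoint matrix is its distance from the positive matrices. Therefore
\[
\nn{(sQ_jAQ_j)_-}_{(q)}\le\nn{(M_j)_-}_{(q)}+s^2\nn{Q_jYQ_j}_{(q)}.
\]
Using both signs of $s$, we conclude that $\mathsf N(A)\le C\ell^{1/2}$.

The seminorm $\mathsf N$ is invariant under the time evolution, so $B:=F^0_1A$ also satisfies $\mathsf N(B)\le C\ell^{1/2}$. Moreover, $E_iBE_j=0$ for $|i-j|>1$. Estimating the three block diagonals separately, we obtain $\nn B_q\le3\mathsf N(B)$. This proves \eqref{eq:lowmoments}.

The function $(1-F(x))/x$ belongs to $H^1(\R)$, so it has an integrable Fourier transform. By \eqref{eq:conservation},
\[
(1-F^0_\Delta)p(g)=\frac{1-F^0_\Delta}{\ii\nu}\,F_1^0\,\Pi(g')+(1-F^0_\Delta)\,\frac{1-F^0_1}{\ii\nu}\,\Pi(g').
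\]
The first term has norm at most $C\Delta^{-1}\ell^{-1/2}$, by Lemma~\ref{lem:norms}(b) and by \eqref{eq:lowmoments} applied to $\ell g'$. The second has norm at most $C\nn{\Pi(g')}_q\le C$, by Lemma~\ref{lem:local}(b). This is the second assertion. The first follows from the case $\Delta=1$ and \eqref{eq:lowmoments}.
\end{proof}

\section{Sound waves and the heat current}\label{sec:sound}

In this section $\ell$ is large and $L\ge\ell^2$. We abbreviate $\kappa:=\kappa(\ell,t)$, $\eta:=\eta(\ell,t)$, $D:=\kappa+\eta$ and $\Delta_0:=c/(2\ell)$. Until the proof of Theorem~\ref{thm:main} we assume that
\begin{equation}\label{eq:standing}
4\ell/c\le t\le\ell^2,\qquad D\le\ell .
\end{equation}
The sound modes and the heat mode are $\phi_\pm:=\sigma\pm cp$ and $\theta:=e-hn$. By \eqref{eq:conservation2},
\begin{equation}\label{eq:modes}
(\nu\mp ck)\phi_\pm=k\,(b_e\tJ\pm c\tP),\qquad\nu\theta=k\tJ,\qquad\nu\sigma=k\,(c^2p+b_e\tJ).
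\end{equation}

We call $f$ \emph{admissible} if $\widehat f$ is supported in $\mathcal A:=\{k:1\le\ell|k|\le4\}$ and $|\widehat f|\le C\ell$. The set $\mathcal A$ contains at most $CL/\ell$ wave numbers. So Lemma~\ref{lem:variances} gives, for admissible $f$,
\begin{equation}\label{eq:static}
\nn{p(f)}_\omega^2+\nn{\tJ(f)}_\omega^2\le C\ell .
\end{equation}
We first translate the Green--Kubo integrals into bounds on the frequency distribution of the currents and of the modes.

\begin{lem}\label{lem:spectral}
Let $f$ be admissible.
\begin{enumerate}[label=(\alph*)]
\item If $v=\pm c$ and $\Delta\ge1/t$, or if $v=0$ and $\Delta\ge\Delta_0$, then
\[
\nn{\one(|\nu-vk|\le\Delta)\tJ(f)}_\omega^2\le C\ell\kappa\Delta,\qquad\nn{\one(|\nu-vk|\le\Delta)\tP(f)}_\omega^2\le C\ell\eta\Delta .
\]
\item The bound
\[
\nn{\one(|\nu-vk|\ge\Delta)A(f)}_\omega^2\le\frac{CD}{\ell\Delta}
\]
holds in each of the following cases: $A=\phi_\pm$, $v=\pm c$, $\Delta\ge1/t$; \ $A=\theta$, $v=0$, $\Delta\ge\Delta_0$; \ $A\in\{p,\sigma\}$, $v=0$, $\Delta\ge16\Delta_0$.
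\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $\gamma$ be the periodization of the convolution of $\varphi$ with $e^{-x^2/\ell^2}$. Then $\widehat\gamma\ge\ell/C$ on $\mathcal A$. We have $\alpha_u(\tJ(\gamma(\cdot-cu)))=e^{\ii u(\nu-ck)}\tJ(\gamma)$, and a Gaussian integration shows that
\begin{equation}\label{eq:variance}
\sqrt{\pi/2}\;\ell s\,\Gamma_J(\ell,s)=\Big\lVert\int_0^se^{\ii u(\nu-ck)}\dd u\;\big(\tJ(\gamma)-\omega(\tJ(\gamma))\big)\Big\rVert_\omega^2 .
\end{equation}
The time integral has modulus at least $s/2$ where $|\nu-ck|\le1/s$. Take $s=1/\Delta$ and keep only the wave numbers in $\mathcal A$. This proves the claim for $\tJ$ and $v=c$, and the proof for $\tP$ is the same. The reflection $x\mapsto-x$ preserves $K$ and maps $\tJ(\gamma)$ and $\tP(\gamma)$ to $-\tJ(\gamma)$ and $\tP(\gamma)$. This gives the case $v=-c$. The case $v=0$ follows since $c|k|\le8\Delta_0$ on $\mathcal A$.

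(b) By \eqref{eq:modes} and (a), the shell $2^j\Delta\le|\nu-vk|<2^{j+1}\Delta$ contributes at most
\[
C\ell^{-2}(2^j\Delta)^{-2}\cdot\ell D\,2^j\Delta
\]
in the first two cases. Now sum over $j\ge0$. In the third case, $p$ and $\sigma$ are linear combinations of $\phi_\pm$, and $|\nu|\ge\Delta$ implies $|\nu\mp ck|\ge\Delta/2$.
\end{proof}

We now choose the test functions. Let $\widehat g_0\in C_c^\infty(\R)$ be even and non-negative, and positive exactly for $1<|k|<4$. Let $g$ be the corresponding function in Lemma~\ref{lem:moments}. Let $f$ be the function whose Fourier coefficients agree with those of $g^2$ on $\mathcal A$ and vanish elsewhere. Both $g$ and $f$ are real and admissible, and $\widehat g,\widehat f\ge0$. Since $\int g_0^3>0$ and $L\ge\ell^2$, we have
\begin{equation}\label{eq:cubic}
\frac1L\sum_k\widehat f(k)\widehat g(k)=\int_\Lambda g^3\ge\ell/C .
\end{equation}
We abbreviate
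\[
p:=p(g),\qquad X:=\tJ(g),\qquad p_\pm:=F^{\pm c}_{\Delta_0}p .
\]
The observables $p_\pm$ are the right-moving and the left-moving sound wave contained in $p$. Their frequencies satisfy $\Delta_0\le|\nu|\le9\Delta_0$. By Lemma~\ref{lem:moments},
\begin{equation}\label{eq:ppm}
\nn p_q+\nn{p_\pm}_q\le C\ell^{1/2}\qquad(2\le q<\infty).
\end{equation}

We would like to test $X$ against the product of $p$ and $\sigma(g)$. As we have no information on the static susceptibilities, we first correct $\sigma(g)$ by a multiple of the heat mode. Put
\[
\Theta:=\cs{\theta(f),\theta(f)}+\ell,\qquad\lambda:=\Theta^{-1}\cs{\theta(f),\sigma(g)},\qquad B:=\sigma(g)-\lambda\theta(f).
\]

\begin{lem}\label{lem:decomposition}
We have $|\lambda|\le C(D/\ell)^{1/2}$ and $\cs{\theta(f),B}=\lambda\ell$. Moreover,
\begin{equation}\label{eq:decomposition}
p=p_++p_-+r_1,\qquad B=c\,(p_+-p_-)+r_2,\qquad\nn{r_1}_\omega^2+\nn{r_2}_\omega^2\le CD,
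\end{equation}
and
\begin{align}
\nn{\one(|\nu|\ge\Delta)p}_\omega^2+\nn{\one(|\nu|\ge\Delta)B}_\omega^2&\le CD/(\ell\Delta)&&\text{for }\Delta\ge16\Delta_0,\label{eq:off1}\\
\nn{\one(|\nu\mp ck|\ge\Delta)p_\pm}_\omega^2&\le CD/(\ell\Delta)&&\text{for }1/t\le\Delta\le C\Delta_0.\label{eq:off2}
\end{align}
\end{lem}
\begin{proof}
Write $\phi_\pm=\phi_\pm(g)$. Since $2cp=\phi_+-\phi_-$, we have
\[
\phi_\pm\mp2cp_\pm=(1-F^{\pm c}_{\Delta_0})\phi_\pm+F^{\pm c}_{\Delta_0}\phi_\mp .
\]
On the support of $F^{\pm c}_{\Delta_0}$ and for $k\in\mathcal A$ we have $|\nu\pm ck|\ge\Delta_0$. So Lemma~\ref{lem:spectral}(b) gives $\nn{\phi_\pm\mp2cp_\pm}_\omega^2\le CD$. This implies \eqref{eq:off2}, the bound on $r_1$, and
\begin{equation}\label{eq:sigma}
\nn{\sigma(g)-c\,(p_+-p_-)}_\omega^2\le CD .
\end{equation}

Splitting at $|\nu|=1$ and using Lemma~\ref{lem:spectral}(b), we see that $\nn{\theta(f)}_\omega^2\le C\Theta$. By \eqref{eq:sigma}, and because $|\nu|\ge\Delta_0$ on $p_\pm$,
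\[
|\cs{\theta(f),\sigma(g)}|\le CD^{1/2}\nn{\theta(f)}_\omega+C\ell^{1/2}\nn{\one(|\nu|\ge\Delta_0)\theta(f)}_\omega\le C(D\Theta)^{1/2}.
\]
Hence $|\lambda|\le C(D/\Theta)^{1/2}\le C(D/\ell)^{1/2}$ and $\nn{\lambda\theta(f)}_\omega^2\le CD$. Together with \eqref{eq:sigma}, this bounds $r_2$. The identity $\cs{\theta(f),B}=\lambda\ell$ follows from the definitions. Finally, \eqref{eq:off1} follows from Lemma~\ref{lem:spectral}(b), since $|\lambda|\le C$ by \eqref{eq:standing}.
\end{proof}

The three-point function we use is
\[
\cT(A_1,A_2,A_3):=\int_0^{1/2}\tr\Big[\big(\varrho^uA_1\varrho^{1/2-u}A_2\varrho^{1/2}+\varrho^{1/2}A_2\varrho^uA_1\varrho^{1/2-u}\big)A_3\Big]\dd u .
\]
We will estimate $\cT(p,X,B)$ from below and from above. The lower bound is the sum rule expressing that sound carries energy.

\begin{prop}\label{prop:lower}
We have $\cT(p,X,B)\ge\ell/C-C(\ell D)^{1/2}$.
\end{prop}
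\begin{proof}
Let $G$ be a periodic primitive of $g$, and consider the derivation $\delta(A):=\ii[A,n(G)]$. It annihilates functions of the positions and maps $\pp_i$ to $g(x_i)$, so it is an infinitesimal local boost. Since $\delta(K)=p$, Duhamel's formula gives
\[
\delta(\varrho^{1/2})=-\beta\int_0^{1/2}\varrho^u\,p\,\varrho^{1/2-u}\dd u .
\]
The trace of $\delta(\varrho^{1/2}X\varrho^{1/2}B)$ vanishes. Therefore
\begin{equation}\label{eq:sumrule}
\beta\,\cT(p,X,B)=\cs{\delta(X),B}+\cs{X,\delta(B)}.
\end{equation}
From the definitions of the fields we compute
\[
\delta(B)=b_e\,p(g^2)-\lambda\,p(fg),\qquad\delta(X)=\theta(g^2)+\Pi(g^2)+R,
\]
where
\[
R=-\frac18n\big((g^2)''\big)+\frac12\sum_{i\ne j}V'_{ij}\int_{x_j}^{x_i}\big(g(y)-g(x_i)\big)g(y)\dd y .
\]
All derivatives of the coefficients of $R$ are bounded by multiples of $w/\ell$. Hence $\nn R_\omega\le C$ by Lemma~\ref{lem:local}(b).

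The observables $B$ and $X$ contain only wave numbers in $\mathcal A$, so we may replace $g^2$ by $f$ in \eqref{eq:sumrule}. On $\mathcal A$ we have $\Pi(f)=k^{-1}\nu\,p(f)$. Using the self-adjointness of $\nu$ and \eqref{eq:modes}, we get
\[
\cs{\Pi(f),B}=\cs{p(f),\,c^2p+b_eX-\lambda\tJ(f)}.
\]
Thus
\begin{align*}
\beta\,\cT(p,X,B)={}&c^2\cs{p(f),p}+2b_e\cs{p(f),X}+\cs{R,B}\\
&+\lambda\big(\ell-\cs{p(f),\tJ(f)}-\cs{X,p(fg)}\big).
\end{align*}
The first term is at least $\ell/C$, by Lemma~\ref{lem:variances} and \eqref{eq:cubic}. We split the second term at $|\nu|=16\Delta_0$. By Lemma~\ref{lem:spectral} and \eqref{eq:static},
\[
|\cs{p(f),X}|\le C\ell^{1/2}\nn{\one(|\nu|\le16\Delta_0)X}_\omega+C\ell^{1/2}\nn{\one(|\nu|\ge16\Delta_0)p(f)}_\omega\le C(\ell D)^{1/2}.
\]
The third term is $O(\ell^{1/2})$ by \eqref{eq:ppm}, \eqref{eq:decomposition} and \eqref{eq:standing}. In the last term only the part of $fg$ with wave numbers in $\mathcal A$ contributes, and this part is admissible. So the bracket is $O(\ell)$ by \eqref{eq:static}, and the term is $O((\ell D)^{1/2})$ by Lemma~\ref{lem:decomposition}.
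\end{proof}

For the upper bound we need three properties of $\cT$.

\begin{lem}\label{lem:T}
Let $q_i\ge2$ with $\sum_{i=1}^31/q_i=1$.
\begin{enumerate}[label=(\alph*)]
\item $|\cT(A_1,A_2,A_3)|\le\prod_i\nn{A_i}_{q_i}$.
\item If $|\nu-vk|\ge\Delta/2$ on $A_2$, then, with $F':=F^v_{\Delta/4}$,
\[
\cT(A_1,A_2,A_3)=\cT(A_1,A_2,(1-F')A_3)+\cT((1-F')A_1,A_2,F'A_3).
\]
\item If $|\nu|\le\Delta\le1$ on all $A_i$, then $|\cT(A_1,A_2,A_3)-\cT(A_3,A_2,A_1)|\le C\Delta\prod_i\nn{A_i}_{q_i}$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from Lemma~\ref{lem:norms}(c). For (b), evaluate the trace in the eigenbasis. In each term the values of $\nu-vk$ of the three matrix elements add up to zero. Hence $\cT(F'A_1,A_2,F'A_3)=0$.

For (c), let $|z|\le1$. Lemma~\ref{lem:norms}(b), applied to the multiplier $(e^{-\beta z\nu}-1)F(\nu/2\Delta)$, gives $\nn{\varrho^zA_i\varrho^{-z}-A_i}_{q_i}\le C\Delta\nn{A_i}_{q_i}$. Up to an error of the asserted size, we can therefore replace all exponents of $\varrho$ in $\cT$ by $1/3$. The resulting expression is symmetric in $A_1,A_2,A_3$ by the cyclicity of the trace.
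\end{proof}

\begin{prop}\label{prop:upper}
For every $4\le q<\infty$,
\[
|\cT(p,X,B)|\le C\ell^{3/(q-2)}\log\ell\,\Big((\ell\kappa D)^{1/2}+\ell\,(\ell\kappa/t)^{1/2}\Big).
\]
\end{prop}
\begin{proof}
We write $\lesssim$ for an inequality up to a factor $C\ell^{3/(q-2)}$. Let $1/q'=1/2-1/q$. Below, $X'$ will be obtained from $X$ by applying at most two filters or differences of filters. So $\nn{X'}_q\le C\ell$ by Lemma~\ref{lem:local}(b). It will also satisfy $\nn{X'}_2^2\le C\ell\kappa\Delta$ for some $\Delta\ge1/t\ge\ell^{-2}$. Interpolating by Lemma~\ref{lem:norms}(a), with weight $2/(q-2)$ on the exponent $q$, we get $\nn{X'}_{q'}\lesssim(\ell\kappa\Delta)^{1/2}$. Lemma~\ref{lem:T}(a) then yields
\begin{equation}\label{eq:holder}
|\cT(A,X',A')|\lesssim(\ell\kappa\Delta)^{1/2}\min\big\{\nn A_q\nn{A'}_2,\ \nn A_2\nn{A'}_q\big\}.
\end{equation}

\emph{Step 1: frequencies above that of the sound wave.} Let $\Delta_1:=2^7\Delta_0$ and $X_0:=F^0_{\Delta_1}X$. Then $X-X_0$ is the sum of the pieces $X'=(F^0_{2\Delta}-F^0_\Delta)X$ with $\Delta=2^j\Delta_1<1$, $j\ge0$, and of a last piece $X'=(1-F^0_\Delta)X$ with $1\le\Delta<2$. There are $O(\log\ell)$ pieces. Each has $|\nu|\ge\Delta/2$. Each also satisfies $\nn{X'}_2^2\le C\ell\kappa\Delta$, by Lemma~\ref{lem:spectral}(a) or, for the last one, by \eqref{eq:static}.

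Let $F':=F^0_{\Delta/4}$. By Lemma~\ref{lem:T}(b) and \eqref{eq:decomposition},
\[
\cT(p,X',B)=\cT(p,X',(1-F')B)+c\,\cT\big((1-F')p,X',F'(p_+-p_-)\big)+\cT((1-F')p,X',F'r_2).
\]
In the first two terms we use \eqref{eq:off1} for the factor containing $1-F'$, and \eqref{eq:ppm} for the other one. By \eqref{eq:holder}, both are
\begin{equation}\label{eq:scale}
\lesssim(\ell\kappa\Delta)^{1/2}\,\Big(\frac D{\ell\Delta}\Big)^{1/2}\,\ell^{1/2}=(\ell\kappa D)^{1/2}.
\end{equation}
In the third term we use Lemma~\ref{lem:moments} for $(1-F')p$, and $\nn{r_2}_2^2\le CD$. Since $\Delta_1\le\Delta<2$, this term is
\[
\lesssim(\ell\kappa\Delta)^{1/2}\big(\ell^{-1/2}\Delta^{-1}+1\big)D^{1/2}\le C(\ell\kappa D)^{1/2}.
\]

\emph{Step 2: reduction to a single sound wave.} For $X_0$, the bound \eqref{eq:holder} holds with prefactor $(\ell\kappa\Delta_1)^{1/2}\le C\kappa^{1/2}$. By \eqref{eq:decomposition},
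\begin{align*}
\cT(p,X_0,B)={}&\cT(p,X_0,r_2)+c\,\cT(r_1,X_0,p_+-p_-)\\
&+c\,\big(\cT(p_-,X_0,p_+)-\cT(p_+,X_0,p_-)\big)\\
&+c\,\big(\cT(p_+,X_0,p_+)-\cT(p_-,X_0,p_-)\big).
\end{align*}
The first line is $\lesssim(\ell\kappa D)^{1/2}$ by \eqref{eq:ppm} and \eqref{eq:decomposition}. The second line is $\lesssim\Delta_1\kappa^{1/2}\ell\le C\kappa^{1/2}$ by Lemma~\ref{lem:T}(c). It remains to bound $\cT(p_\pm,X_0,p_\pm)$.

\emph{Step 3: low frequencies in the frame of the sound wave.} Let $v=\pm c$. On $X_0$ we have $|\nu-vk|\le2\Delta_1$. So $X_0$ is the sum of $F^v_{8/t}X_0$ and of the pieces $X'=(F^v_{2\Delta}-F^v_\Delta)X_0$ with $\Delta=2^j\cdot8/t<4\Delta_1$, $j\ge0$. Again there are $O(\log\ell)$ pieces, and $\nn{X'}_2^2\le C\ell\kappa\Delta$ by Lemma~\ref{lem:spectral}(a).

We apply Lemma~\ref{lem:T}(b) to $\cT(p_\pm,X',p_\pm)$. In both resulting terms one of the outer factors is $(1-F^v_{\Delta/4})p_\pm$, on which $|\nu-vk|\ge\Delta/8\ge1/t$. We bound this factor by \eqref{eq:off2} and the other one by \eqref{eq:ppm}. This gives \eqref{eq:scale} once more. Finally, by \eqref{eq:holder} and \eqref{eq:ppm},
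\[
|\cT(p_\pm,F^v_{8/t}X_0,p_\pm)|\lesssim(\ell\kappa/t)^{1/2}\,\ell .
\]
Adding all contributions proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L<\infty$, and suppose that both inequalities in \eqref{eq:main} fail. Since $\kappa\ge1$, we then have $D<\ell^{1-\epsilon}$ and $t>\ell^{1+\epsilon}$. So \eqref{eq:standing} holds for large $\ell$. Propositions~\ref{prop:lower} and~\ref{prop:upper} give
\[
\ell\le C\ell^{3/(q-2)}\log\ell\,\Big((\ell\kappa D)^{1/2}+\ell\,(\ell\kappa/t)^{1/2}\Big)\le C\,\ell^{1-\epsilon/2+3/(q-2)}\log\ell .
\]
Choose $q\ge4$ with $3/(q-2)<\epsilon/2$. Then this is false for $\ell\ge\ell_0$, where $\ell_0$ is independent of $t$ and $L$.

Now let $L\to\infty$ along a sequence for which $S_J$ and $S_\Pi$ converge, with $\ell$ and $t$ fixed. These functions are uniformly bounded, so the integrals \eqref{eq:GK} converge uniformly in $0<s\le t$. Hence $\kappa$ and $\eta$ converge, and \eqref{eq:main} also holds for $L=\infty$.

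For $\ell=t^{2/3}$, each of the two inequalities in \eqref{eq:main} implies $\kappa+\eta\ge\ell^{1/2-\epsilon}\ge t^{1/3-\epsilon}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Write $I_J=I_J(t)$ and $I_\Pi=I_\Pi(t)$. For every $\ell$ we have $\kappa(\ell,t)\le I_J$ and $\eta(\ell,t)\le I_\Pi$. If $I_J\ge t^{1/2-2\epsilon}$, then $I_J^2(I_J+I_\Pi)\ge t^{1-4\epsilon}$. Otherwise put $\ell:=t^{1-2\epsilon}/I_J$, so that $t^{1/2}\le\ell\le t$. Then $t\ell^{-1-\epsilon}\ge t^\epsilon I_J>\kappa$. For large $t$ the first inequality in \eqref{eq:main} must therefore hold, and
\[
I_J\,(I_J+I_\Pi)\ge\ell^{1-\epsilon}\ge t^{1-3\epsilon}/I_J .
\]
Since $\epsilon$ is arbitrary, the corollary follows.
\end{proof}

\end{document}
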